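\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{customthm}{Theorem}
\renewcommand{\thecustomthm}{\Alph{customthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{remk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Qab}{\mathbb{Q}^{\mathrm{ab}}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
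\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}

\title{Non-split extensions of $\PSL_2(\F_p)$\\ as regular Galois groups over $\Qab$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be an odd prime. We solve the regular inverse Galois problem over $\Qab$ for all extensions, split or not, of $\PSL_2(\F_p)$ or $\PGL_2(\F_p)$ by a finite abelian group. More generally, the kernel may be solvable with abelian Sylow subgroups, or profinite abelian and topologically finitely generated. In particular, all the groups in an abelianized modular tower of $\PSL_2(\F_p)$, in the sense of Fried, are realized compatibly and with a common finite branch locus. The proof rests on a criterion for embedding problems over a Galois extension whose Sylow subgroups are cyclic or dihedral.
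\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context of the problem}

A finite or profinite group $G$ is {\em regular over} a field $k$ if it is the Galois group of an extension of $k(t)$ in which $k$ is algebraically closed. The {\em regular inverse Galois problem} asks whether all finite groups have this property. The answer is yes over large fields, such as $\Q_p$ (Harbater and Pop, see \cite{Pop}). The classical open cases are $\Q$ and its maximal abelian extension $\Qab$.

Many simple groups are known to be regular over $\Qab$, for instance the classical ones, by the work of Belyi \cite{Belyi}; see \cite{MM} for an account. One would like to build other groups from these by successive extensions. If $\Gamma$ is regular over $k$, then so is every semidirect product $M \rtimes \Gamma$ with $M$ finite abelian \cite[Chapter IV]{MM}. There is no such general result for {\em non-split} extensions. Central extensions lead to obstructions in the Brauer group of $k(t)$, which can be controlled in important cases, as in Mestre's theorem on the double covers of the alternating groups \cite{Mestre}. When $\Gamma$ acts non-trivially on $M$, the obstruction involves the Jacobian of the curve realizing $\Gamma$. This difficulty is specific to the regular problem: the field $\Qab$ has cohomological dimension $1$, but $\Qab(t)$ has cohomological dimension $2$. In particular, results on embedding problems over number fields, such as Demeio's recent theorem on solvable descent \cite{Demeio}, do not provide regular extensions.

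Fried \cite{Fried} singled out a family of test cases. For a prime $\ell$ dividing $|\Gamma|$, the universal $\ell$-Frattini cover of $\Gamma$ is an extension of $\Gamma$ by a free pro-$\ell$ group of finite rank. Abelianizing the kernel gives an extension
\begin{equation} \label{eq:Frattini}
1 \to \Z_\ell^r \to \tilde{\Gamma}_\ell \to \Gamma \to 1.
\end{equation}
The Hurwitz spaces of the finite groups $\tilde{\Gamma}_\ell/\ell^n\Z_\ell^r$ make up the {\em abelianized modular towers} of $\Gamma$. The basic example is $\Gamma = A_5 = \PSL_2(\F_5)$, for which $r = 5,4,6$ when $\ell = 2,3,5$ respectively. It is studied in \cite{Fried} and, for $\ell = 2$, at length by Bailey and Fried \cite{BF}. Over number fields, the main theorems on these towers are non-existence theorems (see Cadoret--Tamagawa \cite{CT}). On the positive side, D\`ebes and Deschamps \cite{DD} realized profinite groups regularly over suitable henselian fields by patching, a method which is not available over $\Qab$.

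In this article we realize the groups \eqref{eq:Frattini} over $\Qab$, for $\Gamma = \PSL_2(\F_p)$ and $\PGL_2(\F_p)$ and for every $\ell$, together with all other extensions of these groups by finite abelian groups. The same question over $\Q$, which is the one Fried was primarily concerned with, is {\em not} answered here. For the infinite groups \eqref{eq:Frattini}, our statement would in fact be false over every number field (Remark \ref{remk:Sharp}).

\subsection{Notations and conventions}

{\em Fields.} All ground fields have characteristic $0$. We write $\bar{K}$ for an algebraic closure of $K$, and $G_K = \Gal(\bar{K}/K)$. The group of all roots of unity is $\mu$, and we fix an isomorphism $\mu \cong \Q/\Z$. For a set $\pi$ of primes, $\mu_\pi$ is the $\pi$-primary part of $\mu$. We put $\Z_\pi = \prod_{\ell \in \pi} \Z_\ell$ and $\Q_\pi = \Z_\pi \otimes \Q$, so that $\Q_\pi/\Z_\pi \cong \mu_\pi$.

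{\em Groups.} The letter $\Gamma$ denotes a finite group. A {\em $\Gamma$-lattice} is a $\Gamma$-module which is free of finite rank over $\Z$. Tensor products are taken over $\Z$, carry the diagonal action, and are written additively. A {\em dihedral} group will always be a dihedral $2$-group of order at least $4$; the Klein four-group is included.

{\em Embedding problems.} Let $L/K$ be a Galois extension with group $\Gamma$. An {\em embedding problem} for $L/K$ is a continuous surjection $G \to \Gamma$ from a profinite group. A {\em weak solution} is a continuous homomorphism $\varphi: G_K \to G$ lifting $G_K \to \Gamma$. Suppose that $K = k(t)$. We call $L/K$ {\em regular} if $k$ is algebraically closed in $L$. We call $\varphi$ a {\em regular solution} if $\varphi(G_{\bar{k}(t)}) = G$ and $\varphi$ is unramified outside finitely many points of $\Pbb^1_k$. If a regular solution exists, then $G$ is regular over $k$.

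\subsection{Statements of the main results}

In \S\ref{sec:Tori}, we translate embedding problems with abelian kernel into equations in tori, and we turn a solution of such an equation into a regular solution. In \S\ref{sec:Dihedral}, we solve these equations when the Sylow subgroups act faithfully on the projective line. The outcome is that all the obstructions, for all abelian kernels, reduce to a single one.

\begin{customthm}[Theorem \ref{thm:Criterion}] \label{A}
Let $K$ be a field containing $\mu$, and $L/K$ a Galois extension whose group $\Gamma$ has cyclic odd Sylow subgroups and a dihedral Sylow $2$-subgroup $P$. All embedding problems for $L/K$ with finite abelian kernel are weakly solvable if and only if $L/L^P$ embeds in a generalized quaternion extension of degree $2|P|$.
\end{customthm}

In \S\ref{sec:Regular}, we construct covers of the line to which this criterion applies.

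\begin{customthm}[Theorem \ref{thm:Abelian}] \label{B}
Let $p$ be an odd prime, and let $\Gamma$ be $\PSL_2(\F_p)$ or $\PGL_2(\F_p)$. There is a regular Galois extension $L/\Qab(t)$ with group $\Gamma$ for which every embedding problem with topologically finitely generated abelian kernel has a regular solution. In particular, the group $\tilde{\Gamma}_\ell$ of \eqref{eq:Frattini} is regular over $\Qab$ for every $\ell$.
\end{customthm}

\begin{customthm}[Theorem \ref{thm:Solvable}] \label{C}
Let $G$ be a finite group, and $N$ a solvable normal subgroup with abelian Sylow subgroups. Then $G$ is regular over $\Qab$ in each of the following cases.
\begin{enumerate}[\rm (i)]
\item $G/N$ is $\PSL_2(\F_p)$ or $\PGL_2(\F_p)$, where $p$ is an odd prime.
\item $G/N$ is $\PSL_2(\F_q)$ or $\PGL_2(\F_q)$, where $q$ is odd and prime to $|N|$.
\item $G/N$ is $A_7$, and $|N|$ is prime to $3$.
\end{enumerate}
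\end{customthm}

These groups are therefore Galois groups over every Hilbertian field containing $\Qab$. For $p = 5$, case (i) covers all extensions of $A_5$ and of $S_5$ by a finite abelian group.

\section{Embedding problems and tori} \label{sec:Tori}

Throughout this \S, we fix a field $K$ containing $\mu$, a Galois extension $L/K$ with group $\Gamma$, and a set $\pi$ of primes. The link between embedding problems and twisted actions on tori is classical; see Saltman \cite{Saltman}. We give proofs because we need profinite kernels and regular solutions.

\subsection{Extensions by lattices}

For a $\Gamma$-lattice $R$, consider the exact sequence of $\Gamma$-modules
\begin{equation} \label{eq:Lattice}
0 \to R \otimes \Z_\pi \to R \otimes \Q_\pi \to R \otimes \mu_\pi \to 0.
\end{equation}
A cocycle $c: \Gamma \to R \otimes \mu_\pi$ determines the subgroup
\[
E_c := \{(v,\gamma) \in (R \otimes \Q_\pi) \rtimes \Gamma : v \text{ maps to } c_\gamma\}.
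\]
It is an extension of $\Gamma$ by $R \otimes \Z_\pi$, and we regard it as a profinite group in which $R \otimes \Z_\pi$ is open. Its class is the image of $[c]$ under the connecting map $\HH^1(\Gamma,R \otimes \mu_\pi) \to \HH^2(\Gamma,R \otimes \Z_\pi)$. This map is bijective, as the middle term of \eqref{eq:Lattice} is a $\Q$-vector space. Thus every extension of $\Gamma$ by the module $R \otimes \Z_\pi$ has the form $E_c$.

\begin{lemm} \label{lemm:Dominate}
Let $G \to \Gamma$ be an embedding problem whose kernel $M$ is a topologically finitely generated abelian pro-$\pi$ group. There exist $R$ and $c$ as above and a continuous surjection $E_c \to G$ over $\Gamma$. If $G = M \rtimes \Gamma$, one may take $c = 0$.
\end{lemm}
\begin{proof}
Choose a free group $F$ of finite rank and a homomorphism $F \to G$ with dense image. Let $F_1$ be the kernel of $F \to \Gamma$, and $R = F_1/[F_1,F_1]$. Then $R$ is a $\Gamma$-lattice. Since $M$ is abelian, we obtain a homomorphism $F/[F_1,F_1] \to G$. Its restriction $R \to M$ extends to a continuous equivariant map $R \otimes \Z_\pi \to M$. Hence the pushout of the extension $F/[F_1,F_1]$ along $R \to R \otimes \Z_\pi$ maps continuously to $G$. The image is compact and dense, so it is $G$. In the split case, use a surjection $\Z_\pi[\Gamma]^m \to M$ instead.
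\end{proof}

\begin{defn}
The extension $L/K$ is {\em $\pi$-unobstructed} if the map
\[
\HH^1(\Gamma,R \otimes \mu_\pi) \to \HH^1(\Gamma,R \otimes L^\times)
\]
is zero for every $\Gamma$-lattice $R$.
\end{defn}

\subsection{Weak solutions}

\begin{cons} \label{cons:Kummer}
Let $c: \Gamma \to R \otimes \mu_\pi$ be a cocycle, and suppose that $u \in R \otimes L^\times$ satisfies
\begin{equation} \label{eq:Torus}
\gamma u - u = c_\gamma \quad \text{for all } \gamma \in \Gamma.
\end{equation}
We attach to $u$ a weak solution $\varphi_u: G_K \to E_c$. Let $\Z[1/\pi]$ be obtained from $\Z$ by inverting the primes in $\pi$, and let $W = \Hom(\Z[1/\pi],\bar{K}^\times)$ be the group of compatible systems of roots. Evaluation at $1$ is a $G_K$-equivariant surjection $W \to \bar{K}^\times$. Its kernel is $\Z_\pi$, and the inverse image of $\mu_\pi$ is $\Hom(\Z[1/\pi],\mu_\pi) = \Q_\pi$. The action of $G_K$ on the latter is trivial, since $\mu \subseteq K$.

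Lift $u$ to $w \in R \otimes W$. Let $s \in G_K$ have image $\gamma \in \Gamma$. By \eqref{eq:Torus}, the element $sw - w$ lies in $R \otimes \Q_\pi$ and maps to $c_\gamma$. We may therefore put
\[
\varphi_u(s) := (sw - w,\gamma) \in E_c.
\]
This is a homomorphism, because $s \mapsto sw - w$ is a cocycle. Write $u = \sum_i e_i \otimes u_i$ in a basis $(e_i)$ of $R$. The restriction of $\varphi_u$ to $G_L$ is $\sum_i e_i \otimes \chi_i$, where $\chi_i: G_L \to \Z_\pi$ is the Kummer character of $u_i$. In particular, $\varphi_u$ is continuous.
\end{cons}

\subsection{Regular solutions}

\begin{prop} \label{prop:Regular}
Suppose that $K = k(t)$, where $\mu \subseteq k$, and that $L/K$ is regular. Let $G \to \Gamma$ be an embedding problem whose kernel is a topologically finitely generated abelian pro-$\pi$ group. If $L/K$ is $\pi$-unobstructed, or if $G \to \Gamma$ is split, then there is a regular solution.
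\end{prop}
\begin{proof}
By Lemma \ref{lemm:Dominate}, we may assume that $G = E_c$ and that \eqref{eq:Torus} has a solution $u$. Let $Y$ be the smooth projective $k$-curve with function field $L$.

We first observe that infinitely many closed points of $Y$ have trivial stabilizer in $\Gamma$. Write $L = k(t,f)$ with $f \notin k$. There is a dense open subset $Y_0 \subseteq Y$ on which $t$ is \'etale and $(t,f)$ is an immersion into the affine plane. For all but finitely many $a \in k$, the fibre $f^{-1}(a)$ is contained in $Y_0$. A point $y$ of such a fibre is unramified over $\Pbb^1_k$ and has residue field $k(t(y),a) = k(t(y))$. Hence its decomposition group is trivial.

For a closed point $y$, let $\ord_y: R \otimes L^\times \to R$ be the map induced by the valuation at $y$. Let $e_1,\ldots,e_r$ be a basis of $R$. Choose closed points $y_1,\ldots,y_r$ with trivial stabilizers, lying in distinct orbits, and such that $\ord_{y_i}(u) = 0$. By weak approximation, there exists $f_i \in L^\times$ with a simple zero at $y_i$ and with valuation $0$ at all the other points of these $r$ orbits. Put
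\[
u' := u + \sum_{i=1}^r \sum_{\gamma \in \Gamma} \gamma e_i \otimes \gamma f_i.
\]
The added term is $\Gamma$-invariant, so $u'$ also satisfies \eqref{eq:Torus}. Moreover, $\ord_{y_i}(u') = e_i$.

By the description of $\varphi_{u'}$ on $G_L$, the geometric inertia group at a point above $y_i$ is mapped onto $e_i \otimes \Z_\pi$. Thus $\varphi_{u'}(G_{\bar{k}(t)})$ contains $R \otimes \Z_\pi$. It also surjects onto $\Gamma$, since $L/K$ is regular, and so it equals $E_c$. Finally, $\varphi_{u'}$ can only ramify at the branch points of $L/K$ and at the images of the finitely many points $y$ with $\ord_y(u') \neq 0$.
\end{proof}

\section{Cyclic and dihedral groups} \label{sec:Dihedral}

Let $P$ be a finite group. Recall that a $P$-module $A$ is {\em cohomologically trivial} if its Tate cohomology vanishes in all degrees, for all subgroups of $P$. If two terms of a short exact sequence have this property, then so does the third. We need the following two results of Nakayama and Tate \cite[Chapter IX, \S 5]{Serre}.
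\begin{enumerate}[(NT1)]
\item If $\HH^1(H,A) = \HH^2(H,A) = 0$ for every subgroup $H \subseteq P$, then $A$ is cohomologically trivial.
\item If $A$ is cohomologically trivial and $R$ is a $P$-lattice, then $R \otimes A$ is cohomologically trivial.
\end{enumerate}
Our aim is to factor the inclusion $\mu \subseteq L^\times$ through a module which is cohomologically trivial for a given Sylow subgroup. By (NT2), this takes care of all lattices at once.

\subsection{A cohomologically trivial group of units} \label{subsec:Units}

Let $k = \Qab$, and let $P$ be a non-trivial cyclic group or a dihedral group. We embed $P$ in $\PGL_2(k)$ as the group generated by
\[
\begin{pmatrix} \zeta & 0 \\ 0 & 1 \end{pmatrix}
\quad \text{and, in the dihedral case,} \quad
\begin{pmatrix} 0 & 1 \\ 1 & 0 \end{pmatrix},
\]
for a suitable $\zeta \in \mu$. Let $\tilde{P} \subseteq \GL_2(k)$ be generated by the same matrices and the scalars in $\mu$. It is a torsion group, and we have a central extension
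\begin{equation} \label{eq:Binary}
1 \to \mu \to \tilde{P} \to P \to 1.
\end{equation}
We regard $V = k^2$ as the space of linear forms on $\Pbb^1_k$. Thus $P$ acts on $\Pbb^1_k$ and on its function field.

\begin{cons} \label{cons:Units}
Let $\Sigma \subseteq \Pbb^1(\bar{k})$ be the set of points with non-trivial stabilizer in $P$. It is finite and non-empty. Its points are $k$-rational, because the eigenvalues of the elements of $\tilde{P}$ lie in $\mu$. In each $P$-orbit of $\Sigma$, choose a point and a non-zero form in $V$ vanishing at it. Let $\Lambda \subseteq V$ be the union of the $\tilde{P}$-orbits of the chosen forms. We define
\[
A \subseteq k(\Pbb^1)^\times
\]
to be the subgroup generated by the quotients $\lambda/\lambda'$ with $\lambda,\lambda' \in \Lambda$. It is stable under $P$ and contains $\mu$.
\end{cons}

\begin{lemm} \label{lemm:Trivial}
The $P$-module $A$ is cohomologically trivial.
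\end{lemm}
\begin{proof}
Suppose that two forms in $\Lambda$ vanish at the same point. They belong to the same $\tilde{P}$-orbit, so their ratio is an eigenvalue of an element of $\tilde{P}$, and it lies in $\mu$. An element of $A$ with trivial divisor is a product of such ratios. Hence $A \cap \bar{k}^\times = \mu$. Furthermore, every divisor of degree $0$ supported on $\Sigma$ is the divisor of an element of $A$.

Put $\Omega = \bar{k}(\Pbb^1)$ and $B = \bar{k}^\times A \subseteq \Omega^\times$. By the above, $B$ is the group of units of $\Pbb^1_{\bar{k}} \setminus \Sigma$. Since $\Sigma \neq \varnothing$, we have exact sequences of $P$-modules
\begin{gather}
1 \to B \to \Omega^\times \to \Div(\Pbb^1_{\bar{k}} \setminus \Sigma) \to 0, \label{eq:B} \\
1 \to A \to B \to \bar{k}^\times/\mu \to 1. \label{eq:A}
\end{gather}
For every subgroup $H \subseteq P$, the group $\HH^1(H,\Omega^\times)$ vanishes by Hilbert's Theorem 90, and $\HH^2(H,\Omega^\times) \subseteq \Br(\Omega^H)$ vanishes by Tsen's theorem. So $\Omega^\times$ is cohomologically trivial, by (NT1). The last term of \eqref{eq:B} is a free $\Z[P]$-module, as $P$ acts freely outside $\Sigma$. Hence $B$ is cohomologically trivial. The last term of \eqref{eq:A} is a $\Q$-vector space, and the lemma follows.
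\end{proof}

\subsection{Specialization}

Keep the notations of paragraph \ref{subsec:Units}. Let $L/K'$ be a Galois extension with group $P$, where $\mu \subseteq K'$.

\begin{lemm} \label{lemm:Specialize}
If the map $\HH^2(P,\mu) \to \HH^2(P,L^\times)$ is zero, then there is a $P$-equivariant homomorphism $A \to L^\times$ which is the identity on $\mu$.
\end{lemm}
\begin{proof}
Lift each $\gamma \in P$ to $s_\gamma \in \tilde{P}$, and write $s_\gamma s_\delta = a_{\gamma,\delta}s_{\gamma\delta}$ with $a_{\gamma,\delta} \in \mu$. By assumption, there are elements $b_\gamma \in L^\times$ such that $a_{\gamma,\delta}\, b_\gamma\, \gamma(b_\delta) = b_{\gamma\delta}$. The formula
\[
\gamma \ast (v \otimes z) := s_\gamma v \otimes b_\gamma \gamma(z)
\]
then defines a semilinear action of $P$ on $V \otimes_k L$. By Galois descent, $V \otimes_k L = V_0 \otimes_{K'} L$, where $V_0$ is the $K'$-vector space of invariants.

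The elements of $\Lambda$ span finitely many lines, and $K'$ is infinite. We can therefore choose a linear form $V_0 \to K'$ whose $L$-linear extension $\theta: V \otimes_k L \to L$ vanishes at no element of $\Lambda$. Evaluation at the $L$-point of $\Pbb^1_k$ defined by $\theta$ is a homomorphism $A \to L^\times$. It sends $\lambda/\lambda'$ to $\theta(\lambda)/\theta(\lambda')$ and fixes $\mu$. Since $\theta$ is equivariant for $\ast$, we have $\gamma(\theta(\lambda)) = b_\gamma \theta(s_\gamma\lambda)$. Hence
\[
\gamma\left(\frac{\theta(\lambda)}{\theta(\lambda')}\right) = \frac{\theta(s_\gamma\lambda)}{\theta(s_\gamma\lambda')},
\]
which is the required equivariance.
\end{proof}

If $P$ is cyclic, then $\HH^2(P,\mu) = 0$, and the hypothesis of Lemma \ref{lemm:Specialize} always holds. In the dihedral case, we shall check it as follows.

\begin{lemm} \label{lemm:Lift}
Suppose that $P$ is dihedral. Let $P' \to P$ be a central extension with finite cyclic kernel, in which some Klein four-subgroup of $P$ has non-abelian inverse image. If $G_{K'} \to P$ lifts to a continuous homomorphism $G_{K'} \to P'$, then $\HH^2(P,\mu) \to \HH^2(P,L^\times)$ is zero.
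\end{lemm}
\begin{proof}
Embed the kernel in $\mu$, and let $\beta \in \HH^2(P,\mu)$ be the class of the pushout of $P'$. Two commuting elements of $P$ have non-commuting lifts in this pushout, so $\beta \neq 0$. The Schur multiplier $\HH^2(P,\mu)$ of a dihedral group has order $2$ (see \cite[Chapter V, \S 25]{Huppert}), so $\beta$ generates it. The existence of the lifting shows that $\beta$ inflates to zero in $\HH^2(K',\mu)$, hence in $\Br(K')$. It remains to recall that $\HH^2(P,L^\times)$ injects into $\Br(K')$.
\end{proof}

\subsection{The embedding criterion}

The cyclic case of the next statement is a standard consequence of Kummer theory. It is related to the work of Merkurjev and Scavia \cite{MS} on the classes of degree $2$ which are killed by {\em every} Galois extension. In the dihedral case, it is essential to choose the extension.

\begin{thm}[Theorem \ref{A}] \label{thm:Criterion}
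Let $K$ be a field containing $\mu$, and $L/K$ a Galois extension with group $\Gamma$. Let $\pi$ be a set of primes such that, for each $\ell \in \pi$, a Sylow $\ell$-subgroup $P_\ell$ of $\Gamma$ is cyclic or dihedral. The following are equivalent.
\begin{enumerate}[\rm (i)]
\item The extension $L/K$ is $\pi$-unobstructed.
\item Every embedding problem for $L/K$ whose kernel is a finite abelian $\pi$-group has a weak solution.
\item If $2 \in \pi$ and $P_2$ is dihedral, then $L/L^{P_2}$ embeds in a Galois extension whose group is generalized quaternion of order $2|P_2|$.
\item The map $\HH^2(P_\ell,\mu) \to \HH^2(P_\ell,L^\times)$ is zero for all $\ell \in \pi$.
\end{enumerate}
\end{thm}
\begin{proof}
Lemma \ref{lemm:Dominate} and Construction \ref{cons:Kummer} show that (i) implies (ii).

Assume (ii), with $2 \in \pi$ and $P = P_2$ dihedral. Let $\beta \in \HH^2(P,\Z/2)$ be the class of the generalized quaternion group $Q$ of order $2|P|$. By Shapiro's lemma, $\beta$ corresponds to a class $\beta' \in \HH^2(\Gamma,M)$, where $M = \Ind_P^\Gamma \Z/2$. By (ii), the inflation of $\beta'$ to $\HH^2(K,M) = \HH^2(L^P,\Z/2)$ vanishes. This is also the inflation of $\beta$, so $G_{L^P} \to P$ lifts to $Q$. The lifting is surjective, because the kernel of $Q \to P$ lies in the Frattini subgroup of $Q$. This proves (iii).

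The inverse image in $Q$ of a Klein four-subgroup is quaternion of order $8$. Hence (iii) implies (iv), by Lemma \ref{lemm:Lift} and the remark preceding it.

Finally, assume (iv). Let $R$ be a $\Gamma$-lattice, let $\xi \in \HH^1(\Gamma,R \otimes \mu_\pi)$, and let $\xi'$ be its image in $\HH^1(\Gamma,R \otimes L^\times)$. Take $\ell \in \pi$ with $P_\ell \neq 1$, and apply Construction \ref{cons:Units} to $P_\ell$. By Lemma \ref{lemm:Specialize}, the restriction of $\xi'$ to $P_\ell$ is the image of that of $\xi$ under a composite
\[
\HH^1(P_\ell,R \otimes \mu_\pi) \to \HH^1(P_\ell,R \otimes A) \to \HH^1(P_\ell,R \otimes L^\times).
\]
The middle group is zero, by Lemma \ref{lemm:Trivial} and (NT2). Taking corestrictions, we see that the order of $\xi'$ is prime to $\ell$. This is also true when $P_\ell = 1$. As the order of $\xi$ is a product of primes in $\pi$, we get $\xi' = 0$, which is (i).
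\end{proof}

\section{Regular realizations} \label{sec:Regular}

From now on, $k = \Qab$ and $K = k(t)$. We use the fact that $G_k$ has cohomological dimension $1$ \cite[Chapter II, \S 3.3]{SerreCG}.

\subsection{Two-dimensional representations}

The following is a form of Belyi's rigidity argument \cite{Belyi}. We include the proof, since we need the linear representation and not only the resulting cover.

\begin{prop} \label{prop:Belyi}
Let $q$ be an odd prime power, and let $\Gamma$ be $\PSL_2(\F_q)$ or $\PGL_2(\F_q)$. There is a continuous homomorphism $G_K \to \GL_2(\F_q)$, unramified outside $\{0,1,\infty\}$, under which both $G_K$ and $G_{\bar{k}(t)}$ have projective image $\Gamma$.
\end{prop}
\begin{proof}
Let $H$ be $\SL_2(\F_q)$ or $\GL_2(\F_q)$ respectively. It has a pair of generators $a_0,a_1$, where in the first case $a_0$ can be taken to be unipotent and non-trivial. For $\GL_2$, see \cite{Waterhouse}. For $\SL_2$ and $q \neq 9$, this is Dickson's theorem \cite[Chapter 2, Theorem 8.4]{Gorenstein}. For $q = 9$, take a $3$-cycle and a $5$-cycle generating $A_6 = \PSL_2(\F_9)$, and lift them to elements of odd order; the lifts generate $\SL_2(\F_9)$, since this double cover is non-split. In all cases, $a_0$ and $a_1$ generate the algebra $\mathrm{M}_2(\F_q)$.

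Let $\Pi$ be the fundamental group of $\Pbb^1_k \setminus \{0,1,\infty\}$, and $\bar{\Pi}$ the geometric fundamental group, so that $\Pi/\bar{\Pi} = G_k$. The group $\bar{\Pi}$ is free profinite on generators $x_0,x_1$, chosen so that $x_0$, $x_1$ and $x_0x_1$ generate inertia groups at $0$, $1$ and $\infty$. Since $\mu \subseteq k$, each of these inertia groups is central in its decomposition group, and the latter surjects onto $G_k$. Thus $\Pi$ preserves the $\bar{\Pi}$-conjugacy class of each of the three elements. Define $\rho: \bar{\Pi} \to H$ by $\rho(x_i) = a_i$.

Let $g \in \Pi$, and put $a_i' = \rho(gx_ig^{-1})$. The matrices $a_0',a_1',a_0'a_1'$ have the same characteristic polynomials as $a_0,a_1,a_0a_1$. The Cayley--Hamilton theorem and the identity
\[
a_0a_1 + a_1a_0 = \tr(a_0)a_1 + \tr(a_1)a_0 + \tr(a_0a_1) - \tr(a_0)\tr(a_1)
\]
show that $1,a_0,a_1,a_0a_1$ is a basis of $\mathrm{M}_2(\F_q)$, whose multiplication table depends only on these polynomials. Hence $a_i \mapsto a_i'$ extends to an automorphism of $\mathrm{M}_2(\F_q)$. It is conjugation by a unique element $r(g) \in \PGL_2(\F_q)$. By uniqueness, $r: \Pi \to \PGL_2(\F_q)$ is a homomorphism extending the projectivization of $\rho$. It is continuous, as $a_0'$ and $a_1'$ are locally constant in $g$.

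We have $r(\bar{\Pi}) = \Gamma$, and we claim that $r(\Pi) = \Gamma$. Only the case of $\PSL_2$ needs an argument. Let $D$ be the decomposition group containing $x_0$. Then $r(D)$ fixes the matrix $a_0$ under conjugation. The centralizer of $a_0$ in $\GL_2(\F_q)$ consists of scalar multiples of unipotent matrices, so $r(D) \subseteq \PSL_2(\F_q)$. The claim follows, since $\Pi = \bar{\Pi}D$.

It remains to lift $r$. Let $\Pi' = \Pi \times_{\PGL_2(\F_q)} \GL_2(\F_q)$. By the definition of $r$, the graph of $\rho$ is a closed normal subgroup of $\Pi'$. The quotient is a central extension of $G_k$ by $\F_q^\times$, and it splits because $\HH^2(k,\F_q^\times) = 0$. The inverse image in $\Pi'$ of a closed complement to $\F_q^\times$ maps isomorphically onto $\Pi$. It is the graph of the required lifting $\Pi \to \GL_2(\F_q)$.
\end{proof}

\subsection{Abelian kernels}

\begin{thm}[Theorem \ref{B}] \label{thm:Abelian}
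Let $(\Gamma,\pi)$ be one of the following pairs.
\begin{enumerate}[\rm (i)]
\item $\Gamma$ is $\PSL_2(\F_p)$ or $\PGL_2(\F_p)$ for an odd prime $p$, and $\pi$ is the set of all primes.
\item $\Gamma$ is $\PSL_2(\F_q)$ or $\PGL_2(\F_q)$ for an odd prime power $q$, and $\pi$ is the set of primes not dividing $q$.
\item $\Gamma = A_7$, and $\pi$ is the set of primes other than $3$.
\end{enumerate}
There is a regular Galois extension $L/K$ with group $\Gamma$ for which every embedding problem whose kernel is a topologically finitely generated abelian pro-$\pi$ group has a regular solution.
\end{thm}
\begin{proof}
Let $q$ be a power of an odd prime $p$. The Sylow $2$-subgroups of $\PSL_2(\F_q)$ and $\PGL_2(\F_q)$ are dihedral, the Sylow $p$-subgroups are isomorphic to $\F_q$, and the others are cyclic \cite[Chapter II, \S 8]{Huppert}. The Sylow subgroups of $A_7$ at $2$, $5$ and $7$ are dihedral of order $8$, cyclic of order $5$, and cyclic of order $7$. So Theorem \ref{thm:Criterion} applies to $(\Gamma,\pi)$ in all three cases.

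In cases (i) and (ii), let $L/K$ be cut out by the projectivization of the representation of Proposition \ref{prop:Belyi}. Then $G_K \to \Gamma$ lifts to the inverse image $\Gamma'$ of $\Gamma$ in $\GL_2(\F_q)$. This is a central extension with cyclic kernel. The inverse image in $\Gamma'$ of a Klein four-subgroup is non-abelian. Indeed, it has order prime to $p$, so if it were abelian, it would be diagonalizable over $\bar{\F}_p$ and its projective image would be cyclic.

In case (iii), let $\Gamma'$ be the non-split double cover of $A_7$. By Mestre's theorem \cite{Mestre}, it is regular over $\Q$, hence over $k$. Let $L/K$ be the $A_7$-subextension of such a realization. The Klein four-subgroup of $A_4 \subseteq A_7$ has quaternion inverse image in $\Gamma'$.

In each case, choose a Sylow $2$-subgroup $P_2$ containing the Klein four-subgroup under consideration. Apply Lemma \ref{lemm:Lift} to $L/L^{P_2}$ and the inverse image of $P_2$ in $\Gamma'$. We obtain condition (iv) of Theorem \ref{thm:Criterion} for $\ell = 2$, and this condition is automatic for the other $\ell \in \pi$. Hence $L/K$ is $\pi$-unobstructed, and Proposition \ref{prop:Regular} concludes the proof.
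\end{proof}

\begin{remk} \label{remk:Sharp}
Applied to \eqref{eq:Frattini}, Theorem \ref{thm:Abelian} gives a tower of regular Galois covers of $\Pbb^1_{\Qab}$, with groups $\tilde{\Gamma}_\ell/\ell^n\Z_\ell^r$ for $n \ge 0$, all unramified outside one finite set. No such tower exists over a number field $k_0$. It would yield a geometrically connected pro-\'etale $\Z_\ell$-cover of a smooth geometrically connected $k_0$-curve $U$. But the kernel of $\pi_1(U)^{\mathrm{ab}} \to G_{k_0}^{\mathrm{ab}}$ is finite, by Katz--Lang \cite[Theorem 1]{KL}. This argument says nothing against realizing each finite level separately over $\Q$.
\end{remk}

\subsection{D\'evissage}

We pass to non-abelian kernels by the usual reduction through the Frattini subgroup $\Phi(G)$.

\begin{thm}[Theorem \ref{C}] \label{thm:Solvable}
Let $(\Gamma,\pi)$ be as in Theorem \ref{thm:Abelian}. Let $G$ be a finite group, and $N$ a normal subgroup with $G/N \cong \Gamma$. If $N$ is a solvable $\pi$-group with abelian Sylow subgroups, then $G$ is regular over $\Qab$.
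\end{thm}
\begin{proof}
We use induction on $|G|$. The Fitting subgroup $M$ of $N$ is normal in $G$. It is nilpotent with abelian Sylow subgroups, hence abelian.

Suppose first that $M \not\subseteq \Phi(G)$. Then $G = MH$ for some proper subgroup $H$. Since $H/(H \cap N) \cong \Gamma$, the group $H$ is regular over $k$ by induction. By the split case of Proposition \ref{prop:Regular}, so is $M \rtimes H$, and therefore so is its quotient $G$.

Suppose now that $M \subseteq \Phi(G)$. Let $M'/M$ be the Fitting subgroup of $N/M$, so that $M'$ is normal in $G$. By a theorem of Gasch\"utz \cite[Chapter III, Satz 3.5]{Huppert}, a normal subgroup of $G$ which is nilpotent modulo a normal subgroup of $G$ contained in $\Phi(G)$ is itself nilpotent. Thus $M'$ is nilpotent, and $M' = M$. A solvable group with trivial Fitting subgroup is trivial, so $N = M$. Hence $N$ is abelian, and Theorem \ref{thm:Abelian} applies.
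\end{proof}

\end{document}
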